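\documentclass[11pt]{article}

\usepackage[a4paper,margin=3cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{mydef}{Definition}[section]
\newtheorem{thm}[mydef]{Theorem}
\newtheorem{prop}[mydef]{Proposition}
\newtheorem{lem}[mydef]{Lemma}
\newtheorem{cor}[mydef]{Corollary}
\newtheorem{question}[mydef]{Question}
\theoremstyle{remark}
\newtheorem{rem}[mydef]{Remark}
\newtheorem{ex}[mydef]{Example}
\newtheorem*{notations}{Notations}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\hgt}{\operatorname{ht}}

\title{Polynomial bounds for $\ell$-Galois exceptional loci}
\author{Claude}
\date{Autonomous unpublished manuscript}

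\begin{document}

\maketitle

\begin{abstract}
Consider an $\ell$-adic local system on a variety over a number field. We prove that the points of degree at most $d$ and logarithmic height at most $h$ whose Galois image is not open in the monodromy group lie on a hypersurface of degree at most $(dh)^c$. This extends Masser's bound for endomorphisms of abelian varieties to all $\ell$-adic local systems, and it is optimal up to the value of $c$. The main tool is a Riemann existence theorem, in any dimension, with a height bound that is polynomial in the degree of the cover. For families with simple derived Mumford-Tate group and quasi-finite period map, we also show that only $O(B^{\varepsilon})$ exceptional points of bounded degree and multiplicative height at most $B$ lie outside the Hodge locus of positive period dimension. In particular, the Tate conjecture holds with $O(B^\varepsilon)$ exceptions on a dense open subset of the moduli space of hypersurfaces of large degree and dimension at least three.
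\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

In a family of varieties over a number field, most fibers have a Galois representation which is as large as the family permits. This paper is about the number of fibers that do not.

Let $K\subset\C$ be a number field, $S\subset\PP^r_K$ a smooth geometrically connected quasi-projective variety of dimension $n\ge1$, and
$$\rho:\pi_1^{\acute{e}t}(S)\to GL_m(\Q_\ell)$$
a continuous representation with image $\Pi$. A point $x\in S(\bar K)$ determines, up to conjugacy, the image $\Pi_x\subset\Pi$ of $\mathrm{Gal}(\bar K/K(x))$.

\begin{mydef}
The \emph{index} of $x$ is $i(x)=[\Pi:\Pi_x]$. We call $x$ \emph{exceptional} if $i(x)=\infty$.
\end{mydef}

If the Zariski closure of $\Pi_x$ has smaller dimension than that of $\Pi$, then $x$ is exceptional. Our bounds therefore apply to the $\ell$-Galois exceptional locus of \cite{Kreutz}, also called the Tate locus. To count points we use the absolute logarithmic Weil height $\hgt$ and the finite sets
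$$S(d,h)=\{x\in S(\bar K)\ :\ [K(x):\Q]\le d,\ \hgt(x)\le h\}.$$

Three results describe what is known.
\begin{enumerate}[(i)]
\item Serre (\cite{Serre}, 10.6) showed that the exceptional points over a fixed number field form a thin set. On a curve, a thin set can have exponentially many points in terms of $h$.
\item Suppose $S$ is a curve and the geometric monodromy group has perfect Lie algebra. Cadoret and Tamagawa \cite{CT} showed that for each $d$ there are finitely many exceptional points of degree at most $d$. Their proof rests on Faltings' theorems and gives no polynomial bound in $d$. In higher dimension one expects that these points are not Zariski dense, see \cite{Cadoret}.
\item For an abelian scheme, Masser \cite{Masser} showed that the points of $S(d,h)$ with extra endomorphisms lie on a hypersurface whose degree is polynomial in $d$ and $h$. A related bound was obtained by sieve methods in \cite{EEHK}.
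\end{enumerate}

Masser's bound is far stronger than thinness, but its proof uses the transcendence theory of abelian varieties. Even for abelian schemes it does not cover all exceptional points, since a Galois image can drop without new endomorphisms appearing.

\begin{question}\label{question}
Does a bound of Masser's type hold for all exceptional points, and for arbitrary families?
\end{question}

\subsection*{Growth of the exceptional locus}

We answer Question \ref{question} affirmatively, with no hypothesis on $\rho$.

\begin{thm}[see Theorem \ref{main}]\label{intromain}
There is a constant $c=c(S,\rho)$ such that, for all integers $d,h\ge2$, the points $x\in S(d,h)$ with
$$i(x)>c\,d^{3n+3}h^n$$
lie on a hypersurface of degree at most $(dh)^c$ which does not contain $S$. In particular, all exceptional points of $S(d,h)$ do.
\end{thm}

On a curve there are thus polynomially many exceptional points in $S(d,h)$. To our knowledge this is new even for abelian schemes. For general $\rho$ neither the power of $d$ nor the power of $h$ can be removed (Example \ref{sharp}). We do not prove the conjectural non-density mentioned in (ii).

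\subsection*{Equations for \'etale covers}

As in \cite{Serre} and \cite{CT}, a point of large index lifts to an \'etale cover of large degree. Ellenberg, Lawrence and Venkatesh \cite{ELV} counted integral points on moduli spaces by applying the method of Bombieri and Pila \cite{BP} on such covers, which they keep fixed as the height grows. For a polynomial bound the cover has to grow with $d$ and $h$, so we need to control its equations.

\begin{thm}[see Theorem \ref{riemann}]\label{introriemann}
Let $U\subset\A^n_\Q$ be the complement of a hypersurface. There is a constant $c=c(U)$ such that every connected finite \'etale cover of $U_{\Qb}$ of degree $D\ge2$ is given birationally by an equation $G(x_1,\dots,x_n,T)=0$ whose degree and logarithmic height are at most $D^c$.
\end{thm}

For curves, Bilu and Strambi \cite{BS} gave equations whose logarithmic height is exponential in $D$. Javanpeykar \cite{Jav}, extending methods of Edixhoven and Couveignes \cite{EC}, gave polynomial bounds for the Arakelov invariants of such covers. We treat curves using Bost's lower bound for the Faltings height, and reach higher dimensions by gluing along a grid of lines.

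\subsection*{Applications to families of varieties}

Now let $\rho$ come from the cohomology of a smooth projective family over $S$. Hodge theory then controls the subvarieties on which geometric monodromy drops. We write $HL_{pos}$ for the Hodge locus of positive period dimension.

\begin{thm}[see Theorem \ref{hodge}]\label{introhodge}
Assume that the derived generic Mumford-Tate group is simple and that the period map contracts no curve. For every $d$ and $\varepsilon>0$ there is a number $I$ such that
$$\#\{x\in S(d,\log B)\setminus HL_{pos}\ :\ i(x)>I\}=O(B^{\varepsilon}).$$
\end{thm}

Baldi, Klingler and Ullmo \cite{BKU} proved that $HL_{pos}$ is a strict closed subvariety in level at least three. Kreutz \cite{Kreutz} transferred this to the $\ell$-adic side, and showed that in a dense open subset of the moduli space, all hypersurfaces which are not defined over $\Qb$ are $\ell$-Galois generic. The next result concerns the algebraic points. For the parallel problem of finding Hodge generic algebraic points, see \cite{BBU}.

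\begin{cor}[see Corollary \ref{hyp}]
Let $w\ge3$, $e\ge5$ and $(w,e)\ne(4,5)$. On a dense open subset of the moduli space of smooth hypersurfaces of degree $e$ in $\PP^{w+1}$, the $\ell$-adic Tate conjecture holds for all but $O(B^\varepsilon)$ points of bounded degree and multiplicative height at most $B$.
\end{cor}

\begin{notations}
We regard $\bar K=\Qb$ as a subfield of $\C$. A subvariety of $S$ is closed, irreducible and defined over $\C$, and its degree is the degree of its closure in $\PP^r$. The letter $c$ denotes constants which may change from line to line. We use Liouville's inequality in the form $\bigl|\log|\alpha|\bigr|\le[\Q(\alpha):\Q]\hgt(\alpha)$ for $\alpha\in\Qb^\times$.
\end{notations}

\section{Local systems and their covers}

In this section we show that points of large index lift to a short list of covers. We also construct sections on these covers.

\subsection{Points of large index}

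An open subgroup $W\subset\Pi$ defines a connected finite \'etale cover $S_W\to S$ of degree $[\Pi:W]$. A point $x$ lifts to $S_W(K(x))$ if and only if a conjugate of $\Pi_x$ is contained in $W$. In that case the field of constants $K_W$ of $S_W$ embeds into $K(x)$.

\begin{lem}\label{levels}
There is a constant $c=c(\rho)$ with the following property. For $I\ge2$, the set $\mathcal W_I$ of open subgroups $W$ with $I<[\Pi:W]\le\ell^{m^2}I$ has at most $I^c$ elements. Every $x$ with $i(x)>I$ lifts to $S_W(K(x))$ for some $W\in\mathcal W_I$.
\end{lem}

\begin{proof}
We may assume $\Pi\subset GL_m(\Z_\ell)$. Let $\Pi(j)$ be the kernel of reduction modulo $\ell^j$. The open subgroups $\Pi_x\Pi(j)$ decrease from $\Pi$ to $\Pi_x$, and each has index at most $\ell^{m^2}$ in the previous one. If $i(x)>I$, one of them lies in $\mathcal W_I$.

The first claim is the polynomial subgroup growth of compact $\ell$-adic Lie groups, and we recall the argument. By \cite{DDMS}, there is a number $\gamma$ such that every closed subgroup of $\Pi$ is topologically generated by $\gamma$ elements. Moreover, $\Pi$ has an open normal uniform subgroup $\Pi'$, and the $\ell^j$-th powers form a subgroup of index $\ell^{j\dim\Pi}$ in $\Pi'$. Take $j$ maximal with $\ell^j\le\ell^{m^2}I$. The orbits of an element of $\Pi'$ on $\Pi/W$ have size dividing $\ell^j$, so each $W\in\mathcal W_I$ contains these powers. Thus $W$ is determined by $\gamma$ elements of a fixed group of order $O(I^{\dim\Pi})$.
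\end{proof}

\subsection{Sections on covers}

\begin{lem}\label{span}
Let $\bar X$ be a smooth projective variety of dimension $n$ over a field of characteristic zero, $\Sigma$ a reduced divisor, and $X=\bar X\setminus\Sigma$. Let $\mathcal H$ be very ample and put $\cM=\omega_{\bar X}(\Sigma)\otimes\mathcal H^{n+1}$. Let $Y\to X$ be finite \'etale, and let $\pi:Y^\nu\to\bar X$ be the normalization of $\bar X$ in $Y$. Then for every geometric point $x$ of $X$, the sections of $\pi^*\cM$ on $Y^\nu$ span $H^0(\pi^{-1}(x),\pi^*\cM)$.
\end{lem}

\begin{proof}
Let $\tilde Y\to Y^\nu$ be a resolution which is an isomorphism over $Y$, and let $\mathcal F$ be the direct image of $\omega_{\tilde Y}$ on $\bar X$. By Koll\'ar's vanishing theorem \cite{Kollar}, $H^i(\bar X,\mathcal F\otimes\mathcal H^j)=0$ for $i,j>0$. Hence $\mathcal F\otimes\mathcal H^{n+1}$ is $0$-regular, and so globally generated. Over $X$ this sheaf is $\pi_*\pi^*\cM$.

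It remains to see that its global sections are regular as sections of $\pi^*\cM$ on the normal variety $Y^\nu$. This can be checked in codimension one. Along a prime divisor above $\Sigma$ with ramification index $e$, the Jacobian of $\pi$ vanishes to order $e-1$, while $\pi^*\Sigma$ has multiplicity $e$.
\end{proof}

Note that $\cM$ does not depend on $Y$.

\section{Equations for \'etale covers}

We fix a nonzero $\Delta\in\Z[x_1,\dots,x_n]$ and put $U=\{\Delta\ne0\}\subset\A^n_\Q$. The aim of this section is the following form of Theorem \ref{introriemann}, which keeps track of the field of definition.

\begin{thm}\label{riemann}
There are constants $k$ and $c$, depending only on $\Delta$, with the following property. Let $E$ be a number field and $\pi:Y\to U_E$ a geometrically connected finite \'etale cover of degree $D\ge2$. Suppose that $y_0\in Y(E)$ satisfies $\hgt(\pi(y_0))\le h$, where $h\ge2$. Then the function field of $Y$ is generated over $E(x_1,\dots,x_n)$ by a function $g\in\cO(Y)$ whose minimal polynomial
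$$G=T^D+G_1T^{D-1}+\dots+G_D$$
satisfies the following: $G_j\in E[x_1,\dots,x_n]$ has degree at most $jk$ in each variable, and its coefficients have height at most $(Dh)^c$.
\end{thm}

Theorem \ref{introriemann} follows by taking $y_0$ above a fixed point of $U(\Q)$.

\subsection{Small subspaces}

In this section, a real number is \emph{small} if it is at most $(Dh)^c$, with $c$ depending only on $\Delta$. Suppose an integer polynomial has small degree, and the logarithm of the sum of the absolute values of its coefficients is small. If we evaluate it at a small number of algebraic numbers of small height, then the value has small height. This applies in particular to determinants of small size.

\begin{mydef}
For $N$ small, a subspace of $\Qb^N$ is \emph{small} if it is spanned by vectors whose coordinates have small height.
\end{mydef}

By Cramer's rule, the reduced echelon basis of a small subspace has coordinates of small height. Hence orthogonal complements of small subspaces are small. So are their sums, their intersections, and their images under matrices with entries of small height. We will only compose a bounded number of these operations.

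\subsection{The case of curves}

Let $C$ be a smooth connected projective curve over $\Qb$, and let $t:C\to\PP^1$ be a finite map of small degree $\nu$. Let $P\in\Z[t]$ be a nonzero polynomial vanishing at all finite branch points, with small degree and coefficients of small height. Finally, let $A$ be a set of integers of small height, of small cardinality, and containing no root of $P$.

\begin{prop}\label{forms}
The image of the evaluation map
$$\mathrm{ev}:H^0(C,\Omega^1_C)\to\Qb^{\,t^{-1}(A)},\qquad\omega\mapsto\bigl((\omega/dt)(y)\bigr)_y,$$
is a small subspace.
\end{prop}

\begin{proof}
We may assume that the genus $\gamma$ of $C$ is positive. The Hurwitz formula gives $2\gamma-2<\nu\deg P$, so $\gamma$ is small. After enlarging $A$ we may assume $|A|\ge\deg P$, and then $\mathrm{ev}$ is injective.

After a finite extension of the ground field, any projective model of a curve is dominated by a semistable one \cite{Liu}. We can therefore choose a number field $F$ over which the points of $t^{-1}(A)$ are rational, and a semistable model $\mathcal C$ over $\cO_F$ on which $t$ extends to a morphism $\mathcal C\to\PP^1_{\cO_F}$. Equip $\Omega=H^0(\mathcal C,\omega_{\mathcal C/\cO_F})$ with the norms $\|\omega\|^2=\frac i2\int\omega\wedge\bar\omega$. Up to a normalizing term linear in $\gamma$, the number $\widehat{\deg}\,\Omega/[F:\Q]$ is the stable Faltings height of the Jacobian. By a theorem of Bost (see \cite{GR}, Appendix), that height is bounded below by an absolute constant times the dimension. Thus
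\begin{equation}\label{bost}
\widehat{\deg}\,\Omega\ge-c_0\gamma\,[F:\Q]
\end{equation}
with $c_0$ absolute.

\emph{Finite places.} We claim that for $\omega\in\Omega$ the function $u=\nu!\,P(t)\,\omega/dt$ is integral over $\cO_F[t]$. This is a form of Lenstra's bound for the different used in \cite{Jav}. It suffices to show that $u$ has no pole on the normalization of $\A^1_{\cO_F}$ in $F(C)$. There is no horizontal pole, because $P(t)$ vanishes to higher order than $dt$ at each ramification point with $t\neq\infty$.

A vertical prime divisor corresponds to a component $\Gamma$ of a special fiber of $\mathcal C$ on which $t$ is not constant. Pass to the completed strict henselization $\cO$ of $\cO_F$ at this prime, with valuation $v$. Choose a point of $\Gamma$ at which $\mathcal C$ is smooth and $t$ is finite. Its completed local ring is $\cO[[s]]$, and the order of vanishing of a power series along $\Gamma$ is the least valuation of its coefficients. Write $t=\sum a_js^j$, and let $j_0\ge1$ be minimal such that $a_{j_0}$ is a unit. Then $j_0\le\deg(t|_\Gamma)\le\nu$. Hence
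$$\operatorname{ord}_\Gamma(dt/ds)\le v(j_0)\le v(\nu!).$$
Since $\omega/ds\in\cO[[s]]$, the claim follows.

Put $\kappa=\nu!\prod_{a\in A}P(a)$, a nonzero integer of small height. By the claim, $\kappa\cdot\mathrm{ev}$ maps $\Omega$ into $\cO_F^{\,t^{-1}(A)}$.

\emph{Infinite places.} For $a\in A$ we have $|P(a)|\ge1$. So $P$ has no zero in a disc of radius $\epsilon$ around $a$, with $\log(1/\epsilon)$ small. The cover splits over this disc, and the mean value inequality gives $\epsilon\,|(\omega/dt)(y)|\le\|\omega\|$. Hence $\kappa\cdot\mathrm{ev}$ has operator norm at most $\exp(b)$ at every infinite place, with $b$ small.

Apply $\bigwedge^\gamma(\kappa\cdot\mathrm{ev})$ to a nonzero element of $\det\Omega$ and sum the local estimates. By (\ref{bost}), the Pl\"ucker point of the image of $\mathrm{ev}$ has height at most
$$\gamma b-\widehat{\deg}\,\Omega/[F:\Q]\le\gamma(b+c_0).$$
The entries of the reduced echelon basis are, up to sign, ratios of Pl\"ucker coordinates. They therefore have small height.
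\end{proof}

We pass from differentials to functions by duality. Write $C_\infty$ for the polar divisor of $t$.

\begin{cor}\label{functions}
If $0\le k<|A|$, the image of the evaluation map $H^0(C,\cO(kC_\infty))\to\Qb^{\,t^{-1}(A)}$ is small.
\end{cor}

\begin{proof}
Put $\mu=|A|-k$ and $\alpha(t)=\prod_{a\in A}(t-a)$. By Serre duality, the image is the orthogonal complement of the space of residues of the forms $\eta/\alpha(t)$ with $\eta\in H^0(C,\Omega^1_C(\mu C_\infty))$. The residue at $y$ is $(\eta/dt)(y)/\alpha'(t(y))$. It is therefore enough to show that the vectors $((\eta/dt)(y))_y$ form a small subspace.

Choose a monic polynomial $q$ of degree $2\mu$ whose roots are distinct integers of small height, none of them a root of $\alpha P$. Let $C'\to C$ be the double cover $z^2=q(t)$. It is ramified, hence connected. The regular differentials on $C'$ are the forms
$$\omega=\omega_0+\eta/z,\qquad\omega_0\in H^0(C,\Omega^1_C),\quad\eta\in H^0(C,\Omega^1_C(\mu C_\infty)).$$
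If $t(y)=a$ and $y^\pm$ are the points above $y$ with $z=\pm\sqrt{q(a)}$, then
$$(\eta/dt)(y)=\tfrac12\sqrt{q(a)}\,\bigl((\omega/dt)(y^+)-(\omega/dt)(y^-)\bigr).$$
Now apply Proposition \ref{forms} to $C'$ and the polynomial $Pq$.
\end{proof}

\subsection{Restriction to a grid}

Let $Y$ be as in Theorem \ref{riemann}. In this subsection we work over $\Qb$.

Put $\mathbf P=(\PP^1)^n$ and $\cL=\cO(\sum_i\{x_i=\infty\})$. We also write $\cL$ for pullbacks of this bundle, and we regard sections of its powers as functions. Let $Y^\nu$ be the normalization of $\mathbf P$ in $Y$. By Lemma \ref{span} there is $k\ge1$, depending only on $\Delta$, such that
$$V=H^0(Y^\nu,\cL^k)$$
surjects onto the space of functions on $\pi^{-1}(x)$ for every $x\in U(\Qb)$.

Independently of $Y$, fix a smooth projective compactification $\bar U$ of $U$ which maps to $\mathbf P$ and has a simple normal crossing boundary $\Sigma$. For $J\subset\{1,\dots,n\}$, call $a\in\A^J$ \emph{good} if it is a regular value of the projection $\bar U\to(\PP^1)^J$, and of its restriction to every intersection of components of $\Sigma$. By generic smoothness there is a nonzero $\Theta\in\Z[x_1,\dots,x_n]$, divisible by $\Delta$, such that $\Theta(a)\ne0$ implies that all coordinate projections of $a$ are good.

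Put $M=kD+1$. The polynomial $\prod_{a\in\{1,\dots,M\}^n}\Theta(x+a)$ has small degree, so it is nonzero at some point $b\in\Z_{\ge0}^n$ with small coordinates. Set
$$A_i=\{b_i+1,\dots,b_i+M\},\qquad Z=\pi^{-1}(A_1\times\dots\times A_n).$$

\begin{prop}\label{grid}
The evaluation map $V\to\Qb^Z$ is injective, and its image is small.
\end{prop}

\begin{proof}
Let $\bar Y$ be the normalization of $\bar U$ in $Y$. Since $Y^\nu$ is normal, $V=H^0(\bar Y,\cL^k)$. For $a\in\prod_{i\in J}A_i$ let $\bar Y_a$ be the fiber of $\bar Y$ over $a$, and put $Z_a=Z\cap\bar Y_a$. If $|J|=n-1$, we call $\bar Y_a$ a \emph{grid curve}.

Since $a$ is good, near any point of $\bar U(\C)$ above $a$ there are coordinates which include both the equations of the branches of $\Sigma$ and the functions $x_i-a_i$ for $i\in J$. The cover is unramified in the latter directions. So $\bar Y$ is locally the product of a normal analytic space and a polydisc with coordinates $x_i-a_i$. In particular $\bar Y_a$ is normal, and each of its components is generically finite over $(\PP^1)^{n-|J|}$. Thus $\cL$ is globally generated and big on each component.

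We claim that for $|J|\le n-1$ the map $H^0(\bar Y_a,\cL^k)\to\Qb^{Z_a}$ is injective, and that its image consists of the functions whose restriction to each grid curve in $\bar Y_a$ extends to a section of $\cL^k$ on that curve. We use descending induction on $|J|$. For $|J|=n-1$ only injectivity is at issue, and it holds because $M>k$.

Let $|J|\le n-2$, and consider the divisor
$$\Xi=\sum_{j\notin J}\ \sum_{a'\in A_j}\bar Y_{(a,a')}\ \in\ |\cL^M|$$
on $\bar Y_a$. Mumford's vanishing theorem (\cite{Mumford}, Theorem 2) says that negative powers of a globally generated big line bundle on a normal projective variety of dimension at least two have no $H^1$. Hence $H^0$ and $H^1$ of $\cL^{k-M}$ vanish, and
$$H^0(\bar Y_a,\cL^k)=H^0(\Xi,\cL^k).$$
Locally, $\Xi$ is the product of a normal space and a union of coordinate hyperplanes. A section on $\Xi$ is therefore the same as a collection of sections on the $\bar Y_{(a,a')}$ which agree on pairwise intersections. These intersections are again fibers of the same kind, so agreement can be tested on the points of $Z$. This follows from the inductive hypothesis, or is trivial if the intersection has dimension zero. The claim follows.

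Take $J=\emptyset$. The image of $V$ is then cut out by the extension conditions on the grid curves. Each component of a grid curve satisfies the hypotheses of Corollary \ref{functions}, with $P$ the restriction of $\Delta$ to the corresponding line. So the image of $V$ is an intersection of small subspaces.
\end{proof}

\subsection{A primitive element over the field of definition}

\begin{proof}[Proof of Theorem \ref{riemann}]
Call $f\in V$ small if its values on $Z$ have small height. By Proposition \ref{grid}, $V$ has a basis of small elements. For $f\in V$ put
$$F(x,T)=\prod_{\pi(y)=x}(T-f(y)).$$
The coefficient of $T^{D-j}$ is a section of $\cL^{jk}$ on $\mathbf P$, that is, a polynomial of degree at most $jk<M$ in each variable. If $f$ is small, Lagrange interpolation on the grid shows that the coefficients of $F$ have small height. It therefore suffices to find a small $g\in V$ which is defined over $E$ and separates the points of a fiber.

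Put $x_0=\pi(y_0)$. The elements of $V$ which do not separate $\pi^{-1}(x_0)$ lie in at most $D^2$ hyperplanes. Hence, for any basis of $V$, some integer combination with coefficients in $[0,D^2]$ separates this fiber. Adding suitable multiples of one such combination to the basis vectors, we find that $V$ has a basis $f_1,\dots,f_s$ of small elements, each of which separates $\pi^{-1}(x_0)$.

Let $f$ be one of them, so that $F_T(x_0,f(y_0))\ne0$. Implicit differentiation gives
$$\partial^\beta f=Q_\beta(x,f)\big/F_T(x,f)^{2|\beta|}.$$
Here $Q_0=T$, and with $\mathcal D_i=F_T\partial_{x_i}-F_{x_i}\partial_T$ we have
$$Q_{\beta+e_i}=F_T\,\mathcal D_iQ_\beta-2|\beta|\,Q_\beta\,\mathcal D_iF_T.$$
Regard $Q_\beta$ as an integer polynomial in $x$, $T$ and the coefficients of $F$. Each step adds a small number to its degree, and multiplies the sum of the absolute values of its coefficients by a small number. Therefore $\partial^\beta f(y_0)$ has small height for $|\beta|\le nkD$.

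The jet map $f\mapsto(\partial^\beta f(y_0))_{|\beta|\le nkD}$ is injective on $V$. Indeed, the norm of a nonzero $f\in V$ is a nonzero polynomial of total degree at most $nkD$, and its order at $x_0$ is at least the order of $f$ at $y_0$. Both $V$ and the jet map are defined over $E$. So the reduced echelon basis of the image corresponds to a basis $g_1,\dots,g_s$ of $V$ defined over $E$. This basis is obtained from $f_1,\dots,f_s$ by inverting a square submatrix of their matrix of jets. Hence the $g_i$ are small, and we take for $g$ a separating integer combination of them.
\end{proof}

\section{Growth of the exceptional locus}

We now use the function $g$ as if it were transcendental over $\Qb(x_1,\dots,x_n)$. We construct an auxiliary function which is small on a whole polydisc, in the manner of Waldschmidt \cite{Wald}. For the use of such functions in point counting, see \cite{Wilkie}.

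\subsection{Points on a cover of large degree}

Write $\mathbb D_s\subset\C^n$ for the closed polydisc of radius $s$.

\begin{lem}\label{charts}
There is a constant $c=c(\Delta)$ with the following property. For $\tau\ge1$ there are at most $c\tau^n$ holomorphic maps $\psi:\mathbb D_3\to U(\C)$, with $|x_i\circ\psi|\le\exp(c\tau)$, such that the sets $\psi(\mathbb D_1)$ cover the set where
$$\phi:=\max(1,|x_1|,\dots,|x_n|,|\Delta|^{-1})\le\exp(\tau).$$
\end{lem}

\begin{proof}
Choose a smooth compactification of $U$ with normal crossing boundary, on which the closed embedding $(x,1/\Delta):U\to\A^{n+1}$ extends to a morphism to $\PP^{n+1}$. The hyperplane at infinity pulls back to a divisor whose support is the boundary.

Take finitely many coordinate polydiscs of radius $\exp(3)$ whose unit polydiscs cover the compactification, and in which the boundary is $z_1\cdots z_s=0$. On such a polydisc, $\phi$ is comparable to $\prod_{j\le s}|z_j|^{-m_j}$ with all $m_j\ge1$. A point of the unit polydisc with $\phi\le\exp(\tau)$ thus satisfies $\log|z_j|\ge-\tau-c$ for $j\le s$. We take the maps $w\mapsto z$ given by $z_j=w_j$ for $j>s$ and by $z_j=\exp(u_j+w_j)$ for $j\le s$. Here $u_j$ runs through the Gaussian integers with $-\tau-c-1\le\operatorname{Re}u_j\le0$ and $|\operatorname{Im}u_j|\le4$.
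\end{proof}

\begin{thm}\label{cover}
There is a constant $c=c(\Delta)$ with the following property. Let $d,h\ge2$ be integers. Let $\pi:\mathcal Y\to U$ be a connected finite \'etale cover over $\Q$ whose geometric components have degree
$$D\ge c\,d^{3n+2}h^n.$$
Then some nonzero $R\in\Q[x_1,\dots,x_n]$ of degree at most $D^c$ vanishes at $\pi(y)$ for all $y\in\mathcal Y(\Qb)$ with $[\Q(y):\Q]\le d$ and $\hgt(\pi(y))\le h$.
\end{thm}

\begin{proof}
Call these points $y$ \emph{admissible}. We may assume that there is one, say $y_0$. Put $E=\Q(y_0)$, and let $Y$ be the component of $\mathcal Y_E$ through $y_0$. It is geometrically connected of degree $D$, and every admissible point has a Galois conjugate on $Y$. So it suffices to find a suitable polynomial over $E$ for the admissible points of $Y$, and to take its norm to $\Q$.

Let $g$ be given by Theorem \ref{riemann}. By Liouville's inequality, admissible points satisfy $\phi\le\exp(\tau)$ with $\tau=c_1dh$. Each map in Lemma \ref{charts} has $D$ lifts to $Y(\C)$. We fix one lift $\psi:\mathbb D_3\to Y(\C)$ and consider the admissible points $y\in\psi(\mathbb D_1)$.

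We have $d,h\le D$, and $g$ is a root of the monic polynomial $G$. Hence there is an integer $L$, with $D\le L\le D^{c_2}$, such that
$$|g\circ\psi|^D\le\exp(L)\ \text{ on }\mathbb D_3,\qquad D\cdot\hgt(g(y))\le L\ \text{ for admissible }y.$$
Consider the $N=DL^n$ monomials $x^\alpha g^j$ with $0\le\alpha_i<L$ and $0\le j<D$. They are linearly independent functions on $Y$. Put
$$\Lambda=c_3Ldh,\qquad J=8d^2\Lambda.$$
We choose the integer $c_3=c_3(\Delta)$ so large that each monomial is bounded by $\exp(\Lambda)$ on $\psi(\mathbb D_3)$, that $nLh+L\le\Lambda$, and that $N$, $J^n$ and $n2^n$ are at most $\exp(\Lambda)$.

Let $\Phi$ be an integer combination of the monomials, with coefficients of absolute value at most $\exp(\Lambda)$. For admissible $y$, the number $\Phi(y)\in E(y)$ has degree at most $d^2$ and height at most $3\Lambda$. Therefore
\begin{equation}\label{liouville}
\Phi(y)=0\quad\text{or}\quad|\Phi(y)|\ge\exp(-3d^2\Lambda).
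\end{equation}
By Cauchy's inequality, the Taylor coefficients $a_\beta$ of $\Phi\circ\psi$ satisfy $|a_\beta|\le3^{-|\beta|}\exp(3\Lambda)$.

Consider the real and imaginary parts of the $J^n$ coefficients $a_\beta$ with all $\beta_i<J$. Divide $[-\exp(3\Lambda),\exp(3\Lambda)]$ into at most $\exp(2J)$ intervals of length at most $\frac12\exp(-J)$. This gives at most $\exp(4J^{n+1})$ boxes. There are at least $\exp(\Lambda N)$ combinations with coefficients in $[0,\exp(\Lambda)]$, and
$$\frac{\Lambda N}{4J^{n+1}}=\frac{D}{4\cdot8^{n+1}c_3^n\,d^{3n+2}h^n}>1$$
if $c$ is large. So two combinations fall in the same box. Their difference $\Phi$ is nonzero, and on $\mathbb D_1$ it satisfies
$$|\Phi\circ\psi|\le J^n\exp(-J)+n2^n3^{-J}\exp(3\Lambda)\le2\exp(4\Lambda-J)<\exp(-3d^2\Lambda).$$
By (\ref{liouville}), $\Phi$ vanishes at all admissible points of $\psi(\mathbb D_1)$.

The norm of $\Phi$ from $Y$ to $U_E$ is a nonzero polynomial of degree at most $nD(L+kD)$. The product of these norms over the $O(\tau^nD)$ choices of $\psi$ is the required polynomial.
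\end{proof}

\subsection{The polynomial bound}

\begin{thm}\label{main}
There is a constant $c=c(S,\rho)$ such that, for all integers $d,h\ge2$, the set
$$\{x\in S(d,h)\ :\ i(x)>c\,d^{3n+3}h^n\}$$
lies on a hypersurface of degree at most $(dh)^c$ which does not contain $S$.
\end{thm}

\begin{proof}
After renumbering the coordinates of $\PP^r$, the ratios $x_i=X_i/X_0$ for $1\le i\le n$ form a transcendence basis of $K(S)$. They define a finite \'etale morphism of $\Q$-schemes $\varphi:S^\circ\to U$, where $S^\circ\subset S$ is dense open and $U=\{\Delta\ne0\}$ for a suitable $\Delta$. This morphism does not increase heights. The complement of $S^\circ$ lies on a fixed hypersurface not containing $S$, so we only consider points of $S^\circ$.

Let $c'$ be the constant of Theorem \ref{cover}, and put $I=c'd^{3n+3}h^n$. By Lemma \ref{levels}, a point $x\in S(d,h)$ with $i(x)>I$ lifts to $S_W(K(x))$ for some $W\in\mathcal W_I$. For such a $W$ we have $[K_W:\Q]\le d$. The geometric components of the cover $S_W|_{S^\circ}\to U$ thus have a degree $D$ with
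$$I/d\le D\le\ell^{m^2}I\deg\varphi.$$
Theorem \ref{cover} gives a nonzero polynomial $R_W$ of degree at most $(dh)^c$ which vanishes at $\varphi(x)$ for all these $x$. Now multiply the at most $I^c$ polynomials $R_W$ and homogenize.
\end{proof}

\begin{ex}\label{sharp}
Let $S=\mathbb G_m$ over $\Q$. Let $\rho$ be the sum of the two Kummer representations given by the $\ell$-power roots of the coordinate and of the constant $2$. Then $\dim\Pi=3$. For $j\in\Z$ and a root of unity $\zeta$, the group $\Pi_{2^j\zeta}$ has dimension $2$. So the number of exceptional points in $S(d,h)$ is at least a constant times $d^2h$.
\end{ex}

We record one geometric consequence.

\begin{cor}
Let $f:\mathcal X\to S$ be smooth and projective with geometrically connected fibers. The points of $S(d,h)$ where the geometric Picard number exceeds the generic one lie on a hypersurface of degree at most $(dh)^c$ which does not contain $S$.
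\end{cor}

\begin{proof}
These points are exceptional for $R^2f_*\Q_\ell(1)$, by the argument of (\cite{Andre96}, \S5). Indeed, if $\Pi_x$ is open, every divisor class on the fiber at $x$ has a finite monodromy orbit. By the theorem of the fixed part it remains a Hodge class under parallel transport. By the Lefschetz $(1,1)$ theorem it is then a divisor class on every fiber.
\end{proof}

\section{Applications to families of varieties}

To count points in higher dimension, we must repeat the argument on subvarieties. We have no polynomial bound for the index of the monodromy group of a subvariety in terms of its degree. We therefore keep the degrees bounded and allow more subvarieties, following the induction of \cite{ELV}. This is the reason for the factor $B^\varepsilon$.

\subsection{Subvarieties of bounded degree}

For a subvariety $Z\subset S$, let $\bar\Pi_Z$ be the closure of the image of $\pi_1(Z^{sm}(\C))$ in $\Pi$. It is defined up to conjugacy. We put $\bar\Pi=\bar\Pi_S$, and say that $Z$ has \emph{open monodromy} if $\bar\Pi_Z$ is open in $\bar\Pi$.

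\begin{rem}\label{hardt}
The smooth loci of the subvarieties of degree at most $\delta$ form a semialgebraic family. By Hardt's theorem \cite{Hardt}, its parameter space is a finite union of connected semialgebraic pieces over which the family is topologically trivial. Over each piece the inclusions into $S(\C)$ are homotopic. So only finitely many conjugacy classes of groups $\bar\Pi_Z$ occur.
\end{rem}

\begin{lem}\label{linear}
Given $n$, $d$ and $\varepsilon>0$, there is an integer $N$ with the following property. Let $\tilde Y$ be a smooth projective $K$-scheme of pure dimension $n$, and let $s_1,\dots,s_N$ be sections of a line bundle $\mathcal N$ over $K$. Then for each $h\geq 1$ there is a set of $O(\exp(\varepsilon h))$ nonzero vectors $a\in\Z^N$, such that every $y\in\tilde Y(\bar K)$ with $[K(y):\Q]\le d$ and $\hgt_{\mathcal N}(y)\le h$ is a zero of one of the sections $\sum a_is_i$.
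\end{lem}

\begin{proof}
Choose integers $J\ge2n(2d+2)/\varepsilon$ and $N>2(2d+2)J^n$. We may assume that $h$ is large. Fix an adelic metric on $\mathcal N$. If $s=\sum a_is_i$ with $|a_i|\le\exp(h)$, and $y$ is as in the statement, the product formula gives
\begin{equation}\label{liouville2}
s(y)=0\quad\text{or}\quad\log\|s(y)\|\ge-2dh-O(1).
\end{equation}

Fix a finite atlas of $\tilde Y(\C)$ trivializing $\mathcal N$. Inside compact subsets of its charts, cover $\tilde Y(\C)$ by $O(\exp(\varepsilon h))$ polydiscs of radius $\exp(-\varepsilon h/2n)$. At the center of one of them, $s$ has at most $J^n$ Taylor coefficients of order less than $J$, each of size $O(\exp(h))$. By the choice of $N$ and the box principle, some $a\ne0$ makes all of them at most $\exp(-(2d+1)h)$ in absolute value. By the choice of $J$, the remainder term is $O(\exp(-(2d+1)h))$ on the polydisc. By (\ref{liouville2}), this section vanishes at all the points $y$ in the polydisc.
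\end{proof}

\begin{prop}\label{iterate}
For every $d$ and $\varepsilon>0$ there are numbers $I$ and $\delta$ with the following property. The points $x\in S(d,\log B)$ with $i(x)>I$ lie on $O(B^\varepsilon)$ subvarieties of degree at most $\delta$, each of which is a point or does not have open monodromy.
\end{prop}

\begin{proof}
We show that, given $\delta_0$, there are $I$ and $\delta_1$ such that the following holds. If $Z$ has positive dimension, degree at most $\delta_0$ and open monodromy, then the points in question on $Z$ lie on $O(B^{\varepsilon/n})$ strict subvarieties of $Z$ of degree at most $\delta_1$, uniformly in $Z$. The proposition follows by applying this at most $n$ times, starting from $Z=S$.

By Remark \ref{hardt}, there is $\iota$ with $[\bar\Pi:\bar\Pi_Z]\le\iota$ for all such $Z$. Choose a smooth projective compactification of $S$ whose boundary is a divisor, and let $\cM$ be as in Lemma \ref{span}. On $S(\bar K)$ we have $\hgt_{\cM}\le c_1\hgt+O(1)$. Let $N\geq 2$ be given by Lemma \ref{linear} for $\varepsilon/(nc_1)$, and put $I=N\iota d$.

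A point $x\in Z$ as above lifts to a point $y\in S_W(K(x))$, with $W$ in the finite set $\mathcal W_I$. Since $[K_W:K]\le d$, the orbits of $\bar\Pi$ on $\Pi/W$ have size at least $N\iota$. The orbits of $\bar\Pi_Z$ then have size at least $N$. So $y$ lies on an irreducible component $Z'$ of the preimage of $Z$ which has degree at least $N$ over $Z$.

For each $W$, fix a $K$-basis of the space of sections in Lemma \ref{span}. By that lemma, some $N$ members of this basis are linearly independent on $Z'$. Apply Lemma \ref{linear} to them, on a resolution of $S_W^\nu$. We obtain $O(B^{\varepsilon/n})$ sections, none vanishing identically on $Z'$, whose zeros contain all the relevant points of $Z'$. Only finitely many covers and $N$-tuples occur, so the bound is uniform in $Z$. By B\'ezout's theorem, the image in $S$ of each of these zero sets on $Z'$ has a bounded number of components, of bounded degree.
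\end{proof}

\subsection{Exceptional points outside the Hodge locus}

Let $f:\mathcal X\to S$ be smooth and projective over $K$. Let $\rho$ be given by its cohomology, or its primitive cohomology, in some degree. For a subvariety $Z$, we write $G_Z$ for the generic Mumford-Tate group and $H_Z$ for the connected algebraic monodromy group. By Andr\'e's theorem (\cite{Andre92}, Theorem 1), $H_Z$ is normal in $G_Z^{der}$. It is trivial only if the period map is constant on $Z$.

The locus $HL_{pos}$ is the union of all $Z$ with $H_Z\ne1$ and $G_Z\ne G_S$. By \cite{CDK}, it is a countable union of strict special subvarieties.

\begin{thm}\label{hodge}
Assume that $G_S^{der}$ is $\Q$-simple and that the period map contracts no curve. For every $d$ and $\varepsilon>0$ there are a number $I$ and a finite union $S'\subset HL_{pos}$ of strict special subvarieties such that
$$\#\{x\in S(d,\log B)\setminus S'\ :\ i(x)>I\}=O(B^\varepsilon).$$
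If the variation of Hodge structure has level at least three, one can take $S'=HL_{pos}$ for all $d$, $\varepsilon$ and $\ell$.
\end{thm}

\begin{proof}
We first show that a subvariety $Z\not\subset HL_{pos}$ of positive dimension has open monodromy. This is the comparison of monodromy groups used in \cite{Kreutz}. We have $H_Z\ne1$ and $G_Z=G_S$, so simplicity gives $H_Z=G_S^{der}=H_S$. The Lie algebra of $\bar\Pi_Z$ is normalized by a Zariski dense subgroup of $H_S$. It is therefore an ideal of the semisimple Lie algebra $\operatorname{Lie}H_S\otimes\Q_\ell$. If it missed a simple factor, an open subgroup of $\bar\Pi_Z$ would have trivial image in that factor, contradicting Zariski density. Hence $\bar\Pi_Z$ is open in $\bar\Pi$.

Take $I$ and $\delta$ from Proposition \ref{iterate}. Consider all subvarieties of positive dimension and degree at most $\delta$ which do not have open monodromy. By Remark \ref{hardt}, the union of their smooth loci is semialgebraic, and we have just seen that it lies in $HL_{pos}$. Decompose it into finitely many connected real analytic cells. By Baire's theorem and analytic continuation, each cell lies in one of the countably many special subvarieties that make up $HL_{pos}$. This gives $S'$. The subvarieties in Proposition \ref{iterate} which are not contained in $S'$ are points, and the bound follows.

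Finally, the main theorem of \cite{BKU} states that $HL_{pos}$ is itself a finite union of strict special subvarieties when $G_S^{der}$ is simple and the level is at least three.
\end{proof}

\subsection{Hypersurfaces and abelian varieties}

\begin{cor}\label{hyp}
Let $w\ge3$, $e\ge5$ and $(w,e)\ne(4,5)$. Suppose that $S$ carries a family of smooth hypersurfaces of degree $e$ in $\PP^{w+1}$ whose moduli map is dominant and quasi-finite. There is a dense open subset $S_0\subset S$ such that, for every $\ell$, $d$ and $\varepsilon>0$, all but $O(B^\varepsilon)$ points $x\in S_0(d,\log B)$ have the following properties.
\begin{enumerate}[(i)]
\item The index $i(x)$ for $H^w_{\mathrm{prim}}$ is bounded by a constant independent of $B$.
\item The $\ell$-adic cohomology of $\mathcal X_x$ is a semisimple Galois module, and the Tate conjecture holds for $\mathcal X_x$ over every finite extension of $K(x)$.
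\end{enumerate}
\end{cor}

\begin{proof}
By \cite{Beauville}, $H_S$ is the symplectic or special orthogonal group of the primitive cohomology. It is simple and equal to $G_S^{der}$. The period map contracts no curve, by the infinitesimal Torelli theorem \cite{Griffiths}. In the stated range the level is at least three \cite{BKU}. So Theorem \ref{hodge} gives (i) with $S_0=S\setminus HL_{pos}$.

If $i(x)$ is finite, the Zariski closure of every open subgroup of $\Pi_x$ contains $H_S\otimes\Q_\ell$. The primitive cohomology is then irreducible under every such subgroup, and contains no nonzero Tate class. The rest of the cohomology is spanned by powers of the hyperplane class. This proves (ii).
\end{proof}

\begin{cor}
Let $S$ be a geometric component of the moduli space of principally polarized abelian varieties of dimension $g$ with full level structure of level at least three. For every $\ell$, $d$ and $\varepsilon>0$ there is a finite union $S'$ of strict special subvarieties such that all but $O(B^\varepsilon)$ points of $S(d,\log B)\setminus S'$ have open Galois image in $GSp_{2g}(\Q_\ell)$.
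\end{cor}

\begin{proof}
Here $G_S^{der}=Sp_{2g}$, and $\Pi$ is open in $GSp_{2g}(\Q_\ell)$. Apply Theorem \ref{hodge}.
\end{proof}

\end{document}
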